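\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Weyl law for subcritical elliptic problems]
{Weyl law, equidistribution and nodal sets for subcritical elliptic problems in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the high energy minimax solutions of
$$-\Delta u=K|u|^{q-2}u\ \hbox{ in }\Omega,\qquad u=0\ \hbox{ on }\partial\Omega,$$
where $\Omega\subset\R^N$ is bounded, $N\ge3$ and $2<q<2^*$. The minimax levels obey a Weyl law with a universal constant, and for $K\equiv1$ the law is uniform up to the critical exponent. For a generic smooth $K$ there is a sequence of solutions whose energy densities equidistribute. For $K\equiv 1$ we prove a Pleijel theorem for every subcritical $q$: a solution at the $k$-th level has at most $(\theta+o(1))k$ nodal domains, with $\theta<1$.
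\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the subcritical problem
\begin{equation}\label{eq1}
\left\{\begin{aligned}
&-\Delta u=K(x)|u|^{q-2}u&&\hbox{in }\Omega,\\
&u=0&&\hbox{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
Here $\Omega\subset\R^N$ is open and bounded, $N\ge3$, and $2<q<2^*=\frac{2N}{N-2}$. The model case is $K\equiv1$.

For $K\equiv1$ and $q=2^*-\e$ with $\e$ small, many nodal solutions have been built by gluing bubbles. Two bubbles of opposite sign exist in any smooth domain \cite{bmp}. Bartsch, D'Aprile and Pistoia \cite{bdp} found four aligned bubbles in convex domains with a symmetry, and asked what happens with more bubbles and in general domains. Towers of bubbles were constructed in \cite{mp,pw}, and polygonal configurations in the ball are studied in \cite{rvw}. In these works the number of bubbles is fixed before $\e$ tends to zero.

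We consider the opposite regime, in which $q$ is any subcritical exponent and the energy tends to infinity. Symmetric minimax methods give an unbounded sequence of critical levels $c_k$ in every domain \cite{ar}. Bahri and Lions \cite{bl} and Tanaka \cite{ta} determined the order of growth:
\begin{equation}\label{BL}
C^{-1}k^\gamma\le c_k\le Ck^\gamma,\qquad \gamma=\frac{2q}{N(q-2)}>1 .
\end{equation}
There is also an analogue of Courant's bound, with at most $k$ nodal domains at the $k$-th level; see \cite{bf,bw}. In one dimension this bound is attained, and the solutions come from Nehari's optimal partitions \cite{ne}. To our knowledge it has not been known whether $c_k/k^\gamma$ converges, whether high energy solutions can spread over the whole of a general domain, or whether Courant's bound is asymptotically attained when $N>1$.

To state our answers we fix the minimax scheme. For $u\in H^1_0(\Omega)\setminus\{0\}$ set
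$$J(u)=\frac12\int_\Omega|\nabla u|^2-\frac1q\int_\Omega K|u|^q,\qquad
R(u)=\frac{\int_\Omega|\nabla u|^2}{\big(\int_\Omega K|u|^q\big)^{2/q}} .$$
Let $i$ be the cohomological index of Fadell and Rabinowitz \cite{fr}, recalled in Appendix A, and let
$$\Lambda_k=\inf\big\{\Lambda\,\big|\,i(\{R<\Lambda\})\ge k\big\},\qquad
c_k=\Big(\frac12-\frac1q\Big)\Lambda_k^{\frac q{q-2}} .$$
Then $c_k$ is a critical value of $J$. The numbers $\Lambda_k$ are also defined for $q=2^*$, and for $q=2$, where they are the Dirichlet eigenvalues. We write $\omega_N$ for the volume of the unit ball, and
$$\sigma=\frac{2^*}{2^*-q}.$$

\begin{theorem}\label{th1}
There is a continuous nonincreasing function $\tau:[2,2^*]\to(0,\infty)$, depending only on $N$, with $\tau(2)=4\pi^2\omega_N^{-2/N}$ and the following property. For every bounded open set $\Omega$, every $q\in(2,2^*)$ and every $K\in L^\sigma(\Omega)$ with $K\ge0$, $K\not\equiv0$,
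$$\lim_{k\to\infty}\frac{c_k}{k^\gamma}=\Big(\frac12-\frac1q\Big)\tau(q)^{\frac q{q-2}}\Big(\int_\Omega K^\sigma\Big)^{1-\gamma}.$$
If $K\equiv1$, then $k^{-2/N}\Lambda_k\to\tau(q)|\Omega|^{\frac2{2^*}-\frac2q}$ uniformly for $q\in[2,2^*]$.
\end{theorem}

The next result locates the solutions. Let $\mathcal K$ be the set of positive functions in $C^\infty(\overline\Omega)$. We say that a sequence $(u_j)$ \emph{equidistributes for $K$} if $\int|\nabla u_j|^2\to\infty$ and
$$\frac{|\nabla u_j|^2\,dx}{\int_\Omega|\nabla u_j|^2}\ \rightharpoonup\ \nu_K:=\frac{K^\sigma dx}{\int_\Omega K^\sigma}\qquad\hbox{as measures on }\overline\Omega .$$

\begin{theorem}\label{th2}
Let $\Omega$ be a smooth bounded domain and $q\in(2,2^*)$.
\begin{enumerate}
\item[(a)] For every $K\in\mathcal K$ there are weights $K_k\to K$ in $C^\infty(\overline\Omega)$, and solutions $u_k$ of \eqref{eq1} with weight $K_k$ and energy $(1+o(1))c_k$, which equidistribute for $K$.
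\item[(b)] For every $K$ in a residual subset of $\mathcal K$, problem \eqref{eq1} has a sequence of nondegenerate solutions which equidistributes for $K$. Their nodal sets converge to $\overline\Omega$ in the Hausdorff distance.
\end{enumerate}
\end{theorem}

The convergence here concerns individual solutions, not averages over several of them.

Our third result needs no genericity. Denote by $m^*(u)$ the number of nonpositive Dirichlet eigenvalues of $-\Delta-(q-1)K|u|^{q-2}$. For $K\equiv1$ each level $c_k$ contains a solution with $m^*\ge k$ (Lemma \ref{morse}), which we call a \emph{$k$-th minimax solution}.

\begin{theorem}\label{th3}
Let $K\equiv1$ and $q\in(2,2^*)$. There are $\theta\in(0,1)$ and $c>0$, depending only on $N$ and $q$, such that in every smooth bounded domain the following holds as $k\to\infty$.
\begin{enumerate}
\item[(a)] Any solution with $J(u)\le c_k$ has at most $(\theta+o(1))k$ nodal domains.
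\item[(b)] Any $k$-th minimax solution satisfies $\mathcal H^{N-1}(\{u=0\}\cap\Omega)\ge c\,|\Omega|^{1-1/N}k^{1/N}$.
\end{enumerate}
\end{theorem}

Part (a) is a nonlinear version of Pleijel's theorem \cite{pl}. Part (b) has the order predicted by Yau's conjecture for eigenfunctions.

Finally we return to the slightly subcritical problem. Let
$$U_{\delta,\xi}(x)=(N(N-2))^{\frac{N-2}4}\Big(\frac{\delta}{\delta^2+|x-\xi|^2}\Big)^{\frac{N-2}2}.$$
A sequence $(u_n)$ is a \emph{sum of $m$ standard bubbles} if $u_n=\sum_{j=1}^m\pm U_{\delta_{j,n},\xi_{j,n}}+o(1)$ in $D^{1,2}(\R^N)$, where
$$\frac{\delta_{j,n}}{\delta_{l,n}}+\frac{\delta_{l,n}}{\delta_{j,n}}+\frac{|\xi_{j,n}-\xi_{l,n}|^2}{\delta_{j,n}\delta_{l,n}}\to\infty\qquad\hbox{for }j\ne l.$$
The solutions of \cite{bmp,bdp,mp,pw} have this form.

\begin{corollary}\label{cor}
Let $N\ge19$, $K\equiv1$ and $k\ge k_0(N)$. If $q_n\uparrow2^*$, no sequence of $k$-th minimax solutions with exponents $q_n$ is a sum of standard bubbles.
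\end{corollary}

Weyl laws for minimax values go back to Gromov \cite{gr}. They were proved for the volume spectrum by Liokumovich, Marques and Neves \cite{lmn}, and for the eigenvalues of the $p$-Laplacian by Mazurowski \cite{ma}. We borrow from \cite{lmn} the device of filling the complement of a domain in a cube. These proofs use a lower bracketing inequality, which is not available for $q>2$ because the $L^q$ mass may concentrate in one piece of a decomposition. We work with the upper inequality alone, and we handle the weight by trading it for volume through a dilation. The passage to rough weights follows Birman and Solomyak \cite{bs}.

The idea of differentiating a Weyl law to obtain equidistribution is due to Marques, Neves and Song \cite{mns}, whose argument yields averages of critical points. To obtain single solutions we let the weight depend on the unknown and apply Struwe's monotonicity trick \cite{st}.

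Pleijel's proof compares two explicit constants, and neither is explicit when $q>2$. We prove instead that the optimal partitions, in the sense of \cite{ne,ctv}, are asymptotically worse than the minimax cycles. The argument resembles Peierls' contour argument: one linear constraint on a block of side $L$ costs one unit of index and saves energy of order $L^{N-1}$.

We do not compute $\tau(q)$ for $q>2$, and we do not know whether Theorem \ref{th2}(b) holds for $K\equiv1$. Nor do we construct solutions with a prescribed number of bubbles.

Section 2 contains the basic estimates on the levels. Sections 3, 4 and 5 prove the three theorems, and Section 6 proves the corollary. The topological facts are gathered in Appendix A.

\section{The minimax levels}

We write $\|\cdot\|_s$ for the $L^s$ norm and set
$$r=\frac q{q-2},\qquad E(u)=R(u)^r,\qquad E_k=\Lambda_k^r,\qquad \N(\Lambda)=i(\{R<\Lambda\}),$$
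adding $\Omega$, $K$ or $q$ to the notation when necessary. If $\|\nabla u\|_2^2=\int K|u|^q$, in particular if $u$ is a solution, then $E(u)$ equals this common value. We shall use the identities
$$\gamma=\frac{2r}N,\qquad \gamma-1=\frac{2}{(q-2)\sigma}.$$
The properties (I1)--(I4) of the index are listed in Appendix A.

\begin{lemma}\label{join}
If $u_1,\dots,u_m$ are nonzero and $u_ju_l=0$ for $j\ne l$, then $E(\sum t_ju_j)\le\sum E(u_j)$ for all $t\ne0$. If $\omega$ and $\omega'$ are disjoint open sets, then $E_{j+k}(\omega\cup\omega')\le E_j(\omega)+E_k(\omega')$.
\end{lemma}

\begin{proof}
Let $a_j=\int K|t_ju_j|^q$. By H\"older's inequality,
$$\Big\|\nabla\sum t_ju_j\Big\|_2^2=\sum R(u_j)a_j^{2/q}\le\Big(\sum E(u_j)\Big)^{1/r}\Big(\sum a_j\Big)^{2/q}.$$
The second assertion follows from the first and (I4).
\end{proof}

We recall the Cwikel--Lieb--Rozenblum inequality (see \cite{ly}): for $V\ge0$, the operator $-\Delta-V$ has at most $C_N\int V^{N/2}$ nonpositive Dirichlet eigenvalues. As in \cite{bl,ta}, it gives the following bound.

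\begin{lemma}\label{clr}
There is $C=C(N)$ such that $\N(\Lambda,K)\le C\Lambda^{N/2}\|K\|_\sigma^{N/q}$ for all $q\in[2,2^*]$, with $\sigma=\infty$ if $q=2^*$.
\end{lemma}

\begin{proof}
By scaling assume $|\Omega|=1$. Let first $K\equiv1$ and $2<q<2^*$, and let $u$ be a $k$-th minimax solution. Since $N(q-2)/2<q$,
\begin{equation}\label{clr1}
k\le C\int_\Omega|u|^{\frac{N(q-2)}2}\le C\Big(\int_\Omega|u|^q\Big)^{\frac{N(q-2)}{2q}}=C\Lambda_k^{N/2},
\end{equation}
with $C$ independent of $q$. As $q$ increases to some $\bar q\le2^*$, the norms $\|u\|_q$ increase to $\|u\|_{\bar q}$, uniformly on compact sets by Dini's theorem. Hence (I3) gives
\begin{equation}\label{left}
\lim_{q\uparrow\bar q}\Lambda_k(q)=\Lambda_k(\bar q).
\end{equation}
So $k\le C\Lambda_k^{N/2}$ also for $q=2^*$. The general case follows from $\int K|u|^q\le\|K\|_\sigma\|u\|_{2^*}^q$ and (I1).
\end{proof}

\section{A packing argument: proof of Theorem \ref{th1}}

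Let $Q=(0,1)^N$. We define $\tau(q)=\inf_kk^{-2/N}\Lambda_k(Q)$, computed with $K\equiv1$. It is positive by Lemma \ref{clr}. For $q=2$ it is Weyl's constant, by P\'olya's inequality for the cube.

\subsection{The case $K\equiv1$}

\begin{lemma}\label{pack}
Let $\gamma\ge1$. Suppose that positive numbers $e_k(\omega)$ are given for all nonempty bounded open sets $\omega$, and that they are nondecreasing in $k$, nonincreasing in $\omega$ and invariant under translations. Suppose also that
$$e_k(t\omega)=t^{-N(\gamma-1)}e_k(\omega),\qquad e_{j+k}(\omega\cup\omega')\le e_j(\omega)+e_k(\omega')\quad\hbox{if }\omega\cap\omega'=\emptyset.$$
Let $A=\inf_kk^{-\gamma}e_k(Q)$. Then $k^{-\gamma}e_k(\omega)\to A|\omega|^{1-\gamma}$ whenever $|\partial\omega|=0$.
\end{lemma}

\begin{proof}
Fix $j$ and $\delta>0$, and let $m=\lceil k/j\rceil$. For large $k$ the set $\omega$ contains $m$ disjoint equal cubes of total volume $(1-\delta)|\omega|$. Therefore
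$$e_k(\omega)\le m^\gamma\big((1-\delta)|\omega|\big)^{1-\gamma}e_j(Q).$$
This gives $\limsup k^{-\gamma}e_k(\omega)\le A|\omega|^{1-\gamma}$.

For the lower bound assume $\overline\omega\subset Q$. Let $\omega'=Q\setminus\overline\omega$ and $k'=\lceil k|\omega'|/|\omega|\rceil$. Then $A(k+k')^\gamma\le e_k(\omega)+e_{k'}(\omega')$. Since $|\omega|+|\omega'|=1$, the upper bound for $\omega'$ yields
$$\liminf k^{-\gamma}e_k(\omega)\ge A|\omega|^{-\gamma}-A|\omega'||\omega|^{-\gamma}=A|\omega|^{1-\gamma}.\qedhere$$
\end{proof}

By Lemma \ref{join} this applies to $e_k=E_k$ for $2<q\le2^*$, with $A=\tau^r$. For $q<2^*$ the formula of Theorem \ref{th1} is equivalent to
\begin{equation}\label{weyl}
\lim_{\Lambda\to\infty}\Lambda^{-N/2}\N(\Lambda,K)=\tau^{-N/2}\|K\|_\sigma^{N/q}.
\end{equation}
Thus \eqref{weyl} holds if $K\equiv1$ and $|\partial\Omega|=0$.

\subsection{General weights and domains}

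\emph{Step 1.} Let $\Omega$ be a union of finitely many open cubes $Q_j$ with disjoint closures, and let $K=K_j>0$ be constant on $Q_j$. Put $t_j=K_j^{\sigma/N}$. The map $u\mapsto t_j^{-(N-2)/2}u(\cdot/t_j)$ preserves $\|\nabla u\|_2$ and multiplies $\int|u|^q$ by $t_j^{N/\sigma}=K_j$. Applying it on each cube, and translating the images apart, we obtain the problem with weight $1$ on a union of cubes of total volume $\sum K_j^\sigma|Q_j|=\int K^\sigma$. So \eqref{weyl} holds in this case.

\emph{Step 2.} Let $\Omega$ be arbitrary and $K=\sum K_j\chi_{Q_j}$, where the $\overline Q_j\subset\Omega$ are disjoint. The lower bound in \eqref{weyl} follows from Step 1 and (I1).

For the upper bound take slightly larger open cubes $Q_j'\supset\overline Q_j$ in $\Omega$, still with disjoint closures. Let $\Omega'=\bigcup Q_j'$ and $K'=\sum K_j\chi_{Q'_j}$. Choose $\zeta\in C_c^\infty(\Omega')$ with $0\le\zeta\le1$ and $\zeta=1$ on $\bigcup Q_j$. For $\delta>0$, the set $\{R<\Lambda\}$ is covered by the open sets
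$$\{\|u\|_2>\delta\|\nabla u\|_2\}\qquad\hbox{and}\qquad\{R<\Lambda,\ \|u\|_2<2\delta\|\nabla u\|_2\}.$$
The first has finite index, independent of $\Lambda$. On the second we have $\|\nabla(\zeta u)\|_2\le(1+C_\zeta\delta)\|\nabla u\|_2$ and $\int K'|\zeta u|^q\ge\int K|u|^q$. By (I1) and (I2),
$$\N(\Lambda,\Omega,K)\le C_\delta+\N\big((1+C_\zeta\delta)^2\Lambda,\Omega',K'\big).$$
We apply Step 1, let $\delta\to0$, and then let $Q_j'$ shrink to $Q_j$.

\emph{Step 3.} Let $K,K'\ge0$ be in $L^\sigma(\Omega)$ and $\delta\in(0,1)$. Since $K\le K'+|K-K'|$, (I2) and Lemma \ref{clr} give
$$\N(\Lambda,K)\le\N\Big(\Lambda,\frac{K'}{1-\delta}\Big)+C\Lambda^{N/2}\Big(\frac{\|K-K'\|_\sigma}\delta\Big)^{N/q}.$$
The same holds with $K$ and $K'$ exchanged. The weights of Step 2 are dense among nonnegative functions in $L^\sigma(\Omega)$, so \eqref{weyl} follows in general.

\subsection{Uniformity in $q$}

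Let $K\equiv1$ and $|\Omega|=1$. For $q=2^*$ the number $\Lambda_k$ does not depend on $\Omega$, because it is invariant under dilations and $\Omega$ lies between two cubes. For $q=2$ we have Weyl's theorem. Hence $k^{-2/N}\Lambda_k(q)\to\tau(q)$ for each $q\in[2,2^*]$. These functions of $q$ are nonincreasing, so the convergence is uniform once we know that $\tau$ is continuous.

Left continuity follows from \eqref{left} and the definition of $\tau$ as an infimum. For $q<q'<2^*$ write $\|u\|_{q'}\le\|u\|_q^{1-\vartheta}\|u\|_{2^*}^\vartheta$. Given $T>1$, either $\|u\|_{2^*}\ge T\|u\|_{q'}$ or $\|u\|_{q'}\le T^{\vartheta/(1-\vartheta)}\|u\|_q$. By (I2) and Lemma \ref{clr},
$$\tau(q')^{-N/2}\le CT^{-N}+T^{N\vartheta/(1-\vartheta)}\tau(q)^{-N/2}.$$
Let $q'\downarrow q$, so that $\vartheta\to0$, and then $T\to\infty$. This proves right continuity, and Theorem \ref{th1}. \qed

\section{A perturbed minimax argument: proof of Theorem \ref{th2}}

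Fix $K\in\mathcal K$ and $\varphi=(\varphi_1,\dots,\varphi_d)\in C^\infty(\overline\Omega,\R^d)$. For $t\in\R^d$ let $K_t=Ke^{t\cdot\varphi}$. For $u\ne0$ let $\mu_{t,u}$ be the probability measure proportional to $K_t|u|^q\,dx$. The main step is the following statement.

\begin{proposition}\label{feed}
There are $t_k\to0$ and solutions $u_k$ of \eqref{eq1} with weight $K_{t_k}$ and energy $(1+o(1))c_k$ such that $\int\varphi\,d\mu_{t_k,u_k}\to\int\varphi\,d\nu_K$.
\end{proposition}

\subsection{Definition of the functional}

On the unit sphere of $H^1_0(\Omega)$ set
$$G_t(u)=\log R(u;K_t)+\frac2q\log\|K_t\|_\sigma .$$
The critical points of $G_t$ are multiples of solutions with weight $K_t$. We have
\begin{equation}\label{dG}
\nabla_tG_t(u)=\frac2q\Big(\int\varphi\,d\nu_{K_t}-\int\varphi\,d\mu_{t,u}\Big).
\end{equation}
The Hessian in $t$ is a combination of covariances of $\varphi$. So the first two derivatives in $t$ are bounded uniformly in $(t,u)$.

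Hence there is $s_0>0$ such that for $0<s\le s_0$ the maximum in
$$\G_s(u)=\max_{t\in\R^d}\Big(G_t(u)-\frac{|t|^2}{2s}\Big)$$
is attained at a unique nondegenerate point $t=t_s(u)$. This point satisfies
\begin{equation}\label{ts}
t=s\nabla_tG_t(u),\qquad|t|\le1 .
\end{equation}
The functional $\G_s$ is even and $C^1$, with $\G_s'(u)=G'_{t_s(u)}(u)$. The map $t_s$ is Lipschitz on each sublevel set of $\G_s$, since $\|u\|_q$ is bounded away from zero there. Along a Palais--Smale sequence of $\G_s$ we may assume $t_s(u_n)\to t$, and then $(u_n)$ is a Palais--Smale sequence of $G_t$. So $\G_s$ satisfies the Palais--Smale condition.

We set
$$g_k(s)=\inf\{c\,|\,i(\{\G_s<c\})\ge k\},\qquad\ell_k=\log(\tau k^{2/N}).$$
The function $g_k$ is nondecreasing.

\subsection{An upper and a lower bound for $g_k$}

\begin{lemma}\label{flat}
If $s_0$ is small enough, then $g_k(s)=\ell_k+o(1)$ uniformly for $s\in(0,s_0]$.
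\end{lemma}

\begin{proof}
Since $\G_s\ge G_0$, Theorem \ref{th1} gives $g_k(s)\ge\ell_k+o(1)$.

Fix a small $\delta>0$. Choose finitely many disjoint open cubes $Q_j\subset\Omega$ with $\sum\nu_K(Q_j)\ge1-\delta$, on each of which $\varphi$ oscillates by at most $\delta$. Let $k_j=\lceil k\nu_K(Q_j)/(1-\delta)\rceil$. By Theorem \ref{th1} on $Q_j$, for large $k$ there are symmetric sets $X_j\subset H^1_0(Q_j)\setminus\{0\}$ with $i(X_j)\ge k_j$ on which
$$E(\,\cdot\,;K)\le(1+C\delta)\,\tau^rk^\gamma\Big(\int_\Omega K^\sigma\Big)^{1-\gamma}\nu_K(Q_j).$$
By (I4) their join has index at least $k$. On $X_j$ we have $E(\,\cdot\,;K_t)\le E(\,\cdot\,;K)\sup_{Q_j}e^{-2t\cdot\varphi/(q-2)}$. Lemma \ref{join} shows that, for every normalized $u$ in the join and all $|t|\le1$,
$$G_t(u)\le\ell_k+Y(t)+C\delta,$$
where
$$Y(t)=\frac1r\log\int e^{-\frac{2t\cdot\varphi}{q-2}}d\nu_K+\frac2{q\sigma}\log\int e^{\sigma t\cdot\varphi}d\nu_K .$$
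Now $Y(0)=0$, and $\nabla Y(0)=0$ because $r(q-2)=q$. So $Y(t)\le|t|^2/(2s_0)$ for $|t|\le1$ if $s_0$ is small, independently of $\delta$ and $k$. Therefore $g_k(s)\le\ell_k+C\delta$ for large $k$.
\end{proof}

\subsection{Proof of Proposition \ref{feed}}

Let $\eta_k=\frac2{s_0}\big(g_k(s_0)-g_k(s_0/2)\big)+\frac1k$. By Lemma \ref{flat}, $\eta_k\to0$. Fix $k$ and drop it from the notation. Since $g$ is monotone, there is $s\in(s_0/2,s_0)$ at which $g$ is differentiable and $g'(s)<\eta$.

For small $h>0$ the set $X_h=\{\G_{s+h}<g(s)+\eta h\}$ has index at least $k$. Using $t_s(u)$ as a competitor in the definition of $\G_{s+h}(u)$, we get
$$\G_s(u)+\frac{h|t_s(u)|^2}{2s(s+h)}\le\G_{s+h}(u)<g(s)+\eta h\qquad\hbox{on }X_h .$$
Hence $|t_s|^2\le4s(s+h)\eta$ on $S_h=X_h\cap\{\G_s\ge g(s)-\eta h\}$.

There is a point $v_h$ within distance $2\sqrt h$ of $S_h$ such that
$$|\G_s(v_h)-g(s)|\le2\eta h,\qquad\|\G_s'(v_h)\|\le C\sqrt h.$$
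Otherwise the quantitative deformation lemma \cite[Lemma 2.3]{wi}, in its odd form on the sphere, would map $X_h$ into $\{\G_s\le g(s)-\eta h\}$. This would contradict the definition of $g(s)$.

Letting $h\to0$ we obtain a critical point $v$ of $\G_s$ at level $g(s)$, with $t:=t_s(v)$ satisfying $|t|\le2s\sqrt\eta$. Then $v$ is a critical point of $G_t$, and $G_t(v)=\ell_k+o(1)$. By \eqref{ts}, $|\nabla_tG_t(v)|\le2\sqrt\eta$. In view of \eqref{dG} and Theorem \ref{th1}, the multiple of $v$ which solves the equation has the required properties. \qed

\subsection{Conclusion}

If $u$ solves \eqref{eq1} and $\phi\in C^\infty(\overline\Omega)$, then
\begin{equation}\label{two}
\int\phi|\nabla u|^2=\int\phi K|u|^q+\frac12\int u^2\Delta\phi,\qquad\int u^2\le CE(u)^{2/q}.
\end{equation}
So at high energy the normalized measures $|\nabla u|^2dx$ and $K|u|^qdx$ have the same weak limits. Take a sequence $(\varphi_j)$ of smooth functions which is dense in $C(\overline\Omega)$. Part (a) follows from Proposition \ref{feed} by letting $d=d(k)\to\infty$ slowly enough.

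For part (b) we need to remove degeneracy without losing the solution.

\begin{lemma}\label{nondeg}
Let $u\ne0$ solve \eqref{eq1} with $K\in\mathcal K$. Arbitrarily close to $(u,K)$ in $H^1_0(\Omega)\times\mathcal K$ there is a pair $(\tilde u,\tilde K)$ such that $\tilde u$ is a nondegenerate solution with weight $\tilde K$.
\end{lemma}

\begin{proof}
Let $V=K|u|^{q-2}$ and $L_0=-\Delta-(q-1)V$, and suppose $0\ne\phi\in\ker L_0$. It suffices to lower the dimension of the kernel by an arbitrarily small perturbation.

The function $u$ is smooth on $\{u\ne0\}$. For $\zeta\in C_c^\infty(\{u\ne0\})$ and small $s$, the function $u_s=(1+s\zeta)u$ satisfies $-\Delta u_s=V_su_s$, where
$$V_s=V-s\,\frac{\dv(u^2\nabla\zeta)}{(1+s\zeta)u^2}.$$
So $u_s$ solves \eqref{eq1} with a weight that tends to $K$ in $\mathcal K$. Its linearization is $L_s=-\Delta-(q-1)V_s$.

Suppose that, for every $\zeta$, the dimension of $\ker L_s$ fails to drop along some sequence $s\to0$. Along that sequence $\phi$ is a limit of functions $\phi_s\in\ker L_s$, and $\int(V_s-V)\phi_s\phi=0$. Dividing by $s$ and passing to the limit, we find that $\psi=\phi/u$ satisfies $\dv(u^2\nabla(\psi^2))=0$ on $\{u\ne0\}$. We also have $\dv(u^2\nabla\psi)=-(q-2)Vu^2\psi$. Together these give
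$$|\nabla\psi|^2=(q-2)V\psi^2 .$$

There is a nodal domain $D$ of $u$ on which $\psi\not\equiv0$, since otherwise $\phi$ would be harmonic. By the last identity and Gronwall's lemma, $\psi$ has no zero in $D$. Moreover $w=\log|\psi|$ has bounded gradient and
$$\dv(u^2\nabla w)=-2(q-2)Vu^2\qquad\hbox{in }D.$$
Test this equation with $\min\{(|u|/\delta-1)^+,1\}$. The left side is $O(\delta)$, while the right side has a negative limit as $\delta\to0$. This is a contradiction.
\end{proof}

Let $\mathcal O_j$ be the set of $K\in\mathcal K$ for which \eqref{eq1} has a nondegenerate solution $u$ with $E(u)>j$ and
$$\Big|E(u)^{-1}\int\varphi_l|\nabla u|^2-\int\varphi_l\,d\nu_K\Big|<\frac1j\qquad\hbox{for }l\le j.$$
This set is open by the implicit function theorem. It is dense by part (a) and Lemma \ref{nondeg}. For $K\in\bigcap_j\mathcal O_j$ we obtain an equidistributed sequence of nondegenerate solutions.

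Suppose that infinitely many of them had no zero in some ball contained in $\Omega$. By the universal estimate for positive solutions \cite[Lemma 2.1]{ps}, they would be uniformly bounded on the concentric ball of half the radius. This contradicts equidistribution and \eqref{two}, and Theorem \ref{th2} is proved. \qed

\section{A Peierls argument: proof of Theorem \ref{th3}}

In this section $K\equiv1$, and $c,C$ denote positive constants depending only on $N$ and $q$. Define the optimal partition levels
$$P_k(\Omega)=\inf\Big\{\sum_{j=1}^kE(u_j)\ \Big|\ u_j\in H^1_0(\Omega)\setminus\{0\},\ u_ju_l=0\hbox{ for }j\ne l\Big\}.$$
They satisfy the hypotheses of Lemma \ref{pack}. Hence $P_k(\Omega)\sim Bk^\gamma|\Omega|^{1-\gamma}$ for smooth domains and for cubes, with $B=B(N,q)$. By Lemma \ref{join} we have $P_k\ge E_k$, so $B\ge A:=\tau^r$.

\begin{proposition}\label{strict}
$B>A$.
\end{proposition}

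A solution $u$ with at least $m$ nodal domains satisfies $E(u)\ge P_m$. So part (a) of Theorem \ref{th3} follows from Proposition \ref{strict}, with $\theta=(A/B)^{1/\gamma}$.

\subsection{An optimal partition of a large cube}

Let $\Omega_\ell=(0,\ell)^N$, and set $\mathfrak g(a)=\min_{x>0}(ax^\gamma-x)$ for $a>0$. This is a negative, strictly increasing function of $a$. By scaling and the definition of $A$,
\begin{equation}\label{gA}
E_j(\Omega_\ell)-j\ge\mathfrak g(A)\ell^N\qquad\hbox{for all }j\ge1 .
\end{equation}
Choose $k$ minimizing $P_k(\Omega_\ell)-k$, and write $P=P_k(\Omega_\ell)$. As $\ell\to\infty$,
\begin{equation}\label{gB}
P-k\le(\mathfrak g(B)+o(1))\ell^N .
\end{equation}
By compactness of the Sobolev embedding, $P$ is attained by functions $u_1,\dots,u_k\ge0$. We normalize them by
$$\|\nabla u_j\|_2^2=\|u_j\|_q^q=E(u_j)=:b_j,$$
and put $U=\sum u_j$.

\begin{lemma}\label{noholes}
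There are $h,\e_0>0$, depending only on $N$ and $q$, such that $U\le C$ and $\int_TU^2\ge\e_0$ for every cube $T\subset\Omega_\ell$ of side $h$.
\end{lemma}

\begin{proof}
We have $b_j\le1$, since otherwise deleting $u_j$ would decrease $P-k$. For $\zeta\ge0$ in $C_c^\infty(\R^N)$ and small $s>0$, the function $(u_j-s\zeta)^+$ may replace $u_j$. Differentiating at $s=0$ shows that $-\Delta u_j\le u_j^{q-1}$ in $\R^N$. Since $\|u_j^{q-2}\|_r\le1$ and $r>N/2$, Moser's estimate gives $u_j\le C$. The supports are disjoint, so $U\le C$.

Fix $\rho$ such that a ball of radius $\rho$ supports a function with $E\le\frac12$, and let $h=4\rho$. Let $B_{2\rho}$ be the ball inscribed in $T$. Set $m_j=\int_{B_{2\rho}}u_j^2$ and $m=\sum m_j$. Take $\zeta$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le1/\rho$, which vanishes on $B_\rho$ and equals $1$ outside $B_{2\rho}$. Testing the differential inequality with $\zeta^2u_j$ gives
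$$\|\nabla(\zeta u_j)\|_2^2\le b_j+Cm_j.$$
By the Sobolev and H\"older inequalities, $m_j\le Cb_j$ and $\|u_j\|_{L^q(B_{2\rho})}^2\le Cb_j$. Together with $u_j\le C$, this gives
$$\int_{B_{2\rho}}u_j^q\le C\min\{m_j,\ m^{1-2/q}b_j\}.$$
If $m$ is small, the right side is at most $b_j/2$. Therefore
$$E(\zeta u_j)\le\frac{(b_j+Cm_j)^r}{\big(b_j-\int_{B_{2\rho}}u_j^q\big)^{r-1}}\le b_j+Cm_j .$$
Replace each $u_j$ by $\zeta u_j$ and add one new function supported in $B_\rho$. This changes $P-k$ by at most $Cm-\frac12$. By minimality, $m$ cannot be small.
\end{proof}

Let $L\ge2$ be an integer, and let $\ell$ be a large multiple of $hL$. Divide $\Omega_\ell$ into $(\ell/hL)^N$ cubical \emph{blocks}, each made of $L^N$ \emph{cells} of side $h$. The interior of the union of two closed cells with a common face is called a \emph{domino}. Lemma \ref{noholes} gives
\begin{equation}\label{Plarge}
k\ge P=\int U^q\ge c\,\ell^N .
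\end{equation}

\subsection{The cost of a change of sign}

Let $X$ be the span of $u_1,\dots,u_k$. For $v\in X$ define
$$\Theta(v)=\Big(\frac12-\frac1q\Big)U^q-\frac12v^2U^{q-2}+\frac1q|v|^q,\qquad F(v)=\Delta v+|v|^{q-2}v .$$
By Young's inequality $\Theta(v)\ge0$, with equality exactly where $|v|=U$. Since $U\le C$, for every $\eta>0$ we have
\begin{equation}\label{theta}
\big||v|-U\big|^q\le\eta+C_\eta\Theta(v).
\end{equation}
The normalization of the $u_j$ gives $\|\nabla v\|_2^2=\int v^2U^{q-2}$. Hence
\begin{equation}\label{JP}
J(v)=\Big(\frac12-\frac1q\Big)P-\int_{\Omega_\ell}\Theta(v).
\end{equation}
The \emph{defect} of $v$ on a domino $D$ is
$$d_D(v)=\|F(v)\|_{H^{-1}(D)}^2+\int_D\Theta(v),$$
where $H^{-1}$ carries the norm dual to $\|\nabla\cdot\|_2$.

\begin{lemma}\label{domino}
There is $\delta\in(0,1)$, depending only on $N$ and $q$, with the following property. If $v,v'\in X$ and $d_D(v),d_D(v')\le\delta$, then the integrals of $vv'$ over the two cells of $D$ have the same sign, and each has modulus at least $\e_0/2$.
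\end{lemma}

\begin{proof}
Otherwise there are counterexamples $U_n,v_n,v_n'$ on a fixed domino $D$, with defects tending to zero. By \eqref{theta}, $|v_n|-U_n\to0$ in $L^q(D)$, so $|v_n|^q$ is uniformly integrable. Since $F(v_n)\to0$ in $H^{-1}(D)$, Caccioppoli's inequality bounds $v_n$ in $H^1_{\rm loc}(D)$. The same holds for $v_n'$.

Along a subsequence, $v_n\to v$ and $v_n'\to v'$ in $L^q(D)$. The limits are bounded solutions of $F=0$ with $|v|=|v'|=\lim U_n$. By Lemma \ref{noholes}, the integral of $v^2$ over each cell is at least $\e_0$. Near a point where $v\ne0$, one of the functions $v\pm v'$ vanishes identically. This function solves a linear equation with bounded potential, so it vanishes in all of $D$ by unique continuation. Thus $v'=\pm v$, which is a contradiction.
\end{proof}

For a block $\mathcal B$ let $d_{\mathcal B}(v)=\sum_{D\subset\mathcal B}d_D(v)$.

\begin{lemma}\label{block}
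There is $\eta>0$, depending only on $N$ and $q$, such that $\int_{\mathcal B}vv'\ne0$ whenever $v,v'\in X$ and $d_{\mathcal B}(v),d_{\mathcal B}(v')\le\eta\delta L^{N-1}$.
\end{lemma}

\begin{proof}
Call a domino in $\mathcal B$ bad if the defect of $v$ or of $v'$ on it exceeds $\delta$. There are at most $2\eta L^{N-1}$ bad dominoes. Let $Y_\pm$ be the set of cells $T\subset\mathcal B$ with $\pm\int_Tvv'\ge\e_0/2$. By Lemma \ref{domino}, a cell outside $Y_+\cup Y_-$ lies only in bad dominoes. Also, every domino with exactly one cell in $Y_+$ is bad, and likewise for $Y_-$.

For any subset $Y$ of the grid $\{1,\dots,L\}^N$, the discrete Poincar\'e inequality bounds $\min\{\#Y,\#Y^c\}$ by $CL$ times the number of edges between $Y$ and $Y^c$. It follows that, if $\eta$ is small, one of the sets $Y_\pm$ contains all but $C\eta L^N$ cells.

On the remaining cells we use $|vv'|\le C(1+\Theta(v)+\Theta(v'))$, which follows from \eqref{theta}. We obtain
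$$\Big|\int_{\mathcal B}vv'\Big|\ge\frac{\e_0}2(1-C\eta)L^N-C\eta L^N,$$
and this is positive for small $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{strict}}

For each block $\mathcal B$ choose $v_{\mathcal B}\in X$ with $d_{\mathcal B}(v_{\mathcal B})\le\eta\delta L^{N-1}$. If there is no such element, set $v_{\mathcal B}=0$. Let
$$X_0=\Big\{v\in X\ \Big|\ \int_{\mathcal B}vv_{\mathcal B}=0\hbox{ for every block }\mathcal B\Big\}.$$
Its dimension is at least $j:=k-(\ell/hL)^N$. By \eqref{Plarge}, $j\ge1$ for large $L$.

By Lemma \ref{block}, every $v\in X_0$ satisfies $d_{\mathcal B}(v)>\eta\delta L^{N-1}$ on every block. The dominoes split into $2N$ families of disjoint sets. Summing over the blocks, we obtain
\begin{equation}\label{gain}
\|F(v)\|_{H^{-1}(\Omega_\ell)}^2+\int_{\Omega_\ell}\Theta(v)\ge c\,\frac{\ell^N}L\qquad\hbox{for all }v\in X_0 .
\end{equation}

Consider the odd continuous map $H(v)=(-\Delta)^{-1}(|v|^{q-2}v)$ on $X_0\setminus\{0\}$. It does not vanish, and $E(H(v))$ is constant on rays. To estimate $E(H(v))$ we may therefore assume
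$$\|\nabla v\|_2^2=\|v\|_q^q=E(v)=:e.$$
Put $f=\|F(v)\|_{H^{-1}(\Omega_\ell)}^2=\|\nabla(H(v)-v)\|_2^2$. Then $H(v)-v$ is orthogonal to $v$ in $H^1_0$, and so
$$e+f=\|\nabla H(v)\|_2^2\le\|v\|_q^{q-1}\|H(v)\|_q .$$
It follows that $R(H(v))\le R(v)\,e/(e+f)$. Since $r>1$,
$$E(H(v))\le\frac{e^2}{e+f}\le e-\frac12\min\{e,f\}.$$
By \eqref{JP}, $P-e\ge\int\Theta(v)$. Combining these inequalities with \eqref{Plarge} and \eqref{gain}, we get
$$P-E(H(v))\ge\frac12\min\Big\{P,\ f+\int\Theta(v)\Big\}\ge c\,\frac{\ell^N}L .$$
Hence $E_j(\Omega_\ell)\le P-c\,\ell^N/L$ by (I1). Now use \eqref{gA} and \eqref{gB}, and let $\ell\to\infty$:
$$\mathfrak g(A)\le\mathfrak g(B)-\frac cL+\frac1{(hL)^N}.$$
Since $N>1$, a large $L$ gives $\mathfrak g(A)<\mathfrak g(B)$, that is, $A<B$. \qed

\subsection{Proof of part (b)}

Let $u$ be a $k$-th minimax solution. Rescale the equation so that $|\Omega|=k$. For large $k$, Theorem \ref{th1} gives $\int|u|^q\le Ck$. The first inequality in \eqref{clr1} does not use the normalization of the volume, so $\int|u|^{N(q-2)/2}\ge ck$. By H\"older's inequality there is $a=a(N,q)>0$ with $|\{|u|>a\}|\ge ck$.

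By the weak type estimate for the maximal function, there is $M=M(N,q)$ such that the set of points $x$ with
\begin{equation}\label{good}
|u(x)|>a,\qquad\int_{B_\rho(x)\cap\Omega}|u|^q\le M\rho^N\quad\hbox{for all }\rho>0
\end{equation}
has measure at least $ck$. Since $q<2^*$, \eqref{good} bounds $u$ in $C^{1,\alpha}(B_{2\rho}(x))$ in terms of $\rho$, provided $B_{4\rho}(x)\subset\Omega$.

There is $\rho=\rho(N,q)$ such that, if \eqref{good} holds and $B_{4\rho}(x)\subset\Omega$, then $u$ takes values above $1/\rho$ and below $-1/\rho$ in $B_\rho(x)$. Otherwise, letting $\rho\to\infty$, we would obtain a nonzero entire solution of one sign. This is excluded by the Liouville theorem of Gidas and Spruck \cite{gs}.

By the gradient bound, $B_{2\rho}(x)$ contains two balls of radius $c$ on which $u$ has opposite signs. Every segment joining these balls meets $\{u=0\}$. Projecting along the line through their centres, we obtain
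$$\mathcal H^{N-1}(\{u=0\}\cap B_{2\rho}(x))\ge c.$$
The points within distance $4\rho$ of $\partial\Omega$ have measure $o(k)$. So there are $ck$ disjoint balls $B_{2\rho}(x)$ of this kind, and the nodal set has measure at least $ck$. Undoing the scaling multiplies this by $(|\Omega|/k)^{1-1/N}$, where $|\Omega|$ is now the original volume. This proves (b). \qed

\section{The slightly subcritical limit: proof of Corollary \ref{cor}}

Let $p=2^*-1$, and let $S$ be the Sobolev constant. Suppose that a sequence $(u_n)$ of $k$-th minimax solutions is a sum of $m$ standard bubbles $U_{j,n}$. Then \eqref{left} gives
\begin{equation}\label{mS}
\Lambda_k(2^*)^{N/2}=\lim\|\nabla u_n\|_2^2=mS^{N/2}.
\end{equation}

We claim that $k\le m(N+2)$. For a standard bubble $U$, the problem $-\Delta\phi=\mu U^{p-1}\phi$ in $D^{1,2}(\R^N)$ has the simple eigenvalue $1$ and the eigenvalue $p$ of multiplicity $N+1$. The next eigenvalue is some $\mu_*>p$. If $k>m(N+2)$, there are $\phi_n$ with
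$$1=\|\nabla\phi_n\|_2^2\le(q_n-1)\int|u_n|^{q_n-2}\phi_n^2$$
which are orthogonal to the first $N+2$ eigenfunctions of each $U_{j,n}$. We have
$$(q_n-1)|u_n|^{q_n-2}\le p\sum_jU_{j,n}^{p-1}+o(1)\qquad\hbox{in }L^{N/2}(\Omega).$$
Rescale $\phi_n$ around the $j$-th bubble, and let $\phi^j$ be the weak limit along a subsequence. The bubbles are asymptotically orthogonal, so $\sum_j\|\nabla\phi^j\|_2^2\le1$. Therefore
$$1\le p\sum_j\int U_{1,0}^{p-1}(\phi^j)^2\le\frac p{\mu_*}<1,$$
which proves the claim.

By \eqref{mS}, $\Lambda_k(2^*)^{N/2}/k\ge S^{N/2}/(N+2)$. By Theorem \ref{th1}, the left side, which does not depend on $\Omega$, tends to $\tau(2^*)^{N/2}\le\tau(2)^{N/2}$ as $k\to\infty$. This is a contradiction for large $k$ as soon as
$$\Big(\frac S{\tau(2)}\Big)^{N/2}=\frac2{N!}\Big(\frac{N(N-2)}4\Big)^{N/2}>N+2 .$$
For $N=19$ the middle term exceeds $21.5$. For $N\ge19$ it grows by a factor of at least $\frac12\big(\frac{N-1}{N+1}\big)^{1/2}(1+\frac2N)^{N/2}>1.1$ from $N$ to $N+1$. So the inequality holds for all $N\ge19$. \qed

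\appendix
\section{Some properties of the cohomological index}

Let $X$ be a symmetric subset of a Banach space with $0\notin X$. Let $w\in H^1(X/\Z_2;\Z_2)$ be the class of the double cover $X\to X/\Z_2$, in singular cohomology. The index is
$$i(X)=\sup\{m\ge1\,|\,w^{m-1}\ne0\},\qquad i(\emptyset)=0.$$
It has the following properties.
\begin{enumerate}
\item[(I1)] If there is an odd continuous map $X\to Y$, then $i(X)\le i(Y)$. Moreover $i(S^{m-1})=m$.
\item[(I2)] If $X$ and $Y$ are open and symmetric, then $i(X\cup Y)\le i(X)+i(Y)$.
\item[(I3)] If $i(X)\ge m$, then some compact symmetric subset of $X$ has index at least $m$.
\item[(I4)] Let $X$ and $Y$ lie in subspaces which meet only at $0$. Then their join $\{(1-s)x+sy\,|\,x\in X,\ y\in Y,\ 0\le s\le1\}$ has index at least $i(X)+i(Y)$.
\end{enumerate}
For (I1) and (I2) see \cite{fr}. Property (I3) holds because $w^{m-1}$ is detected by a singular cycle.

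For (I4) we use Yang's description of the index \cite{ya}. Let $T$ be the antipodal map. The connecting homomorphism of the transfer sequence is the cap product with $w$. Hence $i(X)\ge m$ if and only if there are singular $\Z_2$-chains $a_0,\dots,a_{m-1}$ in $X$ such that $a_0$ has an odd number of points and $\partial a_j=(1+T)a_{j-1}$ for $j\ge1$. Let $b_0,\dots,b_{n-1}$ be such chains in $Y$. The chain $z=(1+T)a_{m-1}$ is a $T$-invariant reduced cycle. Therefore $a_0,\dots,a_{m-1},z*b_0,\dots,z*b_{n-1}$ is such a sequence in the join.

We end with the standard Morse index estimate, in the form used above; compare \cite{bl,ta}.

\begin{lemma}\label{morse}
Let $K\equiv1$ and $2<q<2^*$. Then \eqref{eq1} has a solution with $J(u)=c_k$ and $m^*(u)\ge k$.
\end{lemma}

\begin{proof}
The quotient $R$ is a $C^2$ function on the projective space of $H^1_0(\Omega)$. It satisfies the Palais--Smale condition and has Fredholm Hessians. At a critical point, the sum of its Morse index and nullity is $m^*(u)-1$.

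Suppose that this sum is at most $k-2$ at all critical points of level $\Lambda_k$. By compactness the same holds at nearby levels. Fix a small $\delta>0$. By the perturbation theorem of Marino and Prodi \cite{mpr}, we may change $R$ by much less than $\delta$ so that its critical points with values in $[\Lambda_k-2\delta,\Lambda_k+2\delta]$ are nondegenerate, finite in number and of index at most $k-2$. Choose regular values near $\Lambda_k\pm\delta$. The corresponding pair of sublevel sets has no cohomology in degree $k-1$. So $w^{k-1}$, which is nonzero on the upper set, remains nonzero on the lower one. This contradicts the definition of $\Lambda_k$.
\end{proof}

\end{document}
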